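\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\0}{{\bf o}}
\newcommand{\1}{{\bf 1}}
\newcommand{\vol}{\operatorname{vol}}

\title{The minimal spanning forest has infinitely many trees in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let the range of a random geometric graph on a Poisson process in $\R^d$ increase continuously. The mergers through which finite components are absorbed into the infinite one form the Euclidean minimal spanning forest. We prove that for all large $d$ this forest has infinitely many trees, so the conjecture of Aldous and Steele that it is connected fails in high dimensions. We prove the same for the minimal spanning forest of $\Z^d$ with independent weights when $d\ge 11$, and for sufficiently spread-out lattices when $d\ge7$. In the lattice cases every tree has dimension six. Dimensions $3\le d\le 6$ are not treated.

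AMS classifications: 60D05, 60K35, 82B43.
\end{abstract}

\section{Introduction and statement of results}

Let $d\ge2$ and let $\cH_\la$ be a Poisson process in $\R^d$ of intensity $\la$. The {\em random geometric graph} $G(\cH_\la,r)$ joins two points whenever their Euclidean distance is at most $r$. Write $\la_c$ for the critical intensity when $r=1$. For $r>1$ the graph $G(\cH_{\la_c},r)$ has one infinite component \cite{MR}, and a large box contains one giant component of the same density; see \cite{Penbk}, and \cite{P22} for soft connections in the plane. These results concern a single value of $r$. We ask how the infinite component is assembled as $r$ increases: does it grow from one source or from many?

We consider two weighted graphs. In the {\em Euclidean model} the vertex set is $\cH_{\la_c}$, and every pair $xy$ is an edge, of weight $w(xy):=\|x-y\|-1$. In the {\em lattice model} of range $L\ge1$, the vertex set is $\Z^d$, the edges are the pairs with $0<\|x-y\|_1\le L$, and $w(e):=U_e-p_c$. Here the $U_e$ are independent and uniform on $[0,1]$, and $p_c$ is the critical probability for bond percolation. In either model let $G_\eps$ be the graph of edges with weight at most $\eps$, so that $G_0$ is critical.

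The {\em invasion} from a vertex $x$ is defined by Prim's algorithm. Put $x_0:=x$. For $i\ge1$ let $e_i$ be the lightest edge with exactly one endpoint in $\{x_0,\ldots,x_{i-1}\}$, and let $x_i$ be its other endpoint. This produces a tree rooted at $x$, with vertex set $I(x):=\{x_0,x_1,\ldots\}$. The union of these trees over all $x$ is the {\em minimal spanning forest}. It is acyclic, its components (the {\em trees} of the forest) are infinite, and it is the infinite-volume version of the minimal spanning tree \cite{AS,Al,LPS}.

\begin{Theorem}\label{thE}
There exists $d_0$ such that for all $d\ge d_0$, the minimal spanning forest of the Euclidean model almost surely has infinitely many trees.
\end{Theorem}

For the lattice model we assume the usual two-point condition
\begin{equation}\label{T}
\Pr[x\leftrightarrow y \text{ in } G_0]\asymp (1+\|x-y\|)^{2-d},
\end{equation}
where $\asymp$ means that the ratio is bounded away from $0$ and $\infty$. This holds for $L=1$ and $d\ge11$ \cite{Ha,FH}, and for every $d\ge7$ if $L$ is large enough \cite{HHS}. Let $D_s$ be the ball of radius $s$ about the origin $\0$.

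\begin{Theorem}\label{thL}
Suppose $d\ge7$ and the lattice model satisfies (\ref{T}). Then its minimal spanning forest almost surely has infinitely many trees. For each $\delta>0$ there exists $C$ such that for all $x\ne y$,
\begin{equation}\label{twopt}
\Pr[x\text{ and }y\text{ lie in the same tree}]\le C\|x-y\|^{6-d+\delta}.
\end{equation}
Moreover, almost surely every tree $T$ of the forest satisfies
\begin{equation}\label{dim}
\lim_{s\to\infty}\frac{\log|T\cap D_s|}{\log s}=6 .
\end{equation}
\end{Theorem}

Aldous and Steele \cite{AS} conjectured that the Euclidean forest is a single tree. This is true for $d=2$ \cite{Al}. The forest is also connected for the square lattice \cite{CCN,AM} and for slabs \cite{NTW}. Local properties of the Euclidean forest in high dimensions were studied in \cite{P96}.

Newman and Stein \cite{NS} showed that the number of trees on $\Z^d$ determines the number of ground states of their highly disordered spin glass. They predicted infinitely many trees for $d>8$ and one tree for $d<8$. Jackson and Read \cite{JR} argued instead that the threshold is six, and that above it the trees are six-dimensional. See also \cite{LPS}. To our knowledge, the forest had not been shown to be disconnected in any dimension, for either model. Theorem \ref{thL} confirms the picture of Jackson and Read above six dimensions, given (\ref{T}). In particular, for spread-out lattices the threshold is not eight.

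We use the size of $d$ in Theorem \ref{thE} only through the two estimates (\ref{H}) below, so the conclusion holds for any $d\ge7$ in which they are valid. We do not prove (\ref{twopt}) or (\ref{dim}) for the Euclidean model.

The main work is to show that an invasion in high dimensions has, up to small powers, the behaviour found on regular trees in \cite{AGHS}. At depth $n$ it uses weights at most about $1/n$, and it has at most about $n^2$ vertices of depth up to $n$. For this we need control of the finite components of $G_\eps$ for small $\eps>0$. Recent results on this regime for lattices include \cite{GHL,OA}; we do not use them.

\section{Proof of theorems}

\subsection{Preliminaries}

Assume $d\ge7$ throughout. Constants $c,C\in(0,\infty)$ may change from line to line. They depend only on the model and on parameters declared to be fixed. Events indexed by a small parameter $\eps$ are {\em negligible} if their probability is $O(\eps^A)$ for every $A$, uniformly in any locations involved. We write $|\cdot|$ for cardinality, $\vol$ for Lebesgue measure, and $\cX^x$, $\cX^{x,y}$ for $\cX\cup\{x\}$, $\cX\cup\{x,y\}$. Paths are self-avoiding. Set
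$$
g(x):=(1+\|x\|)^{2-d},\qquad h(x):=(1+\|x\|)^{4-d}.
$$
Since $d\ge7$, we have $h^2\le g\le h\le1$, $g*g\le Ch$ and $g*h\le C$.

For a single value of $\eps$, both models fit the following setting. Let $\sim$ be a symmetric Borel relation on $\R^d$ such that $x\sim y$ implies $\|x-y\|\le R$. Let $G(\cX)$ be the graph which it induces on $\cX$, and put $A^+:=\{y:y\sim x\text{ for some }x\in A\}$. Let $\cC_x$ be the vertex set of the component of $x$ in $G(\cH_\la^x)$, and let $\tau_\la(x,y):=\Pr[x\leftrightarrow y\text{ in }G(\cH_\la^{x,y})]$. We assume that for all $x,y$ and all $\mu\in[\la_c/2,\la_c)$,
\begin{equation}\label{H}
\tau_{\la_c}(x,y)\le Cg(x-y),\qquad \int\tau_\mu(x,z)\,dz\asymp(\la_c-\mu)^{-1}.
\end{equation}

In the Euclidean model, $x\sim y$ means $\|x-y\|\le1$. Then $G_\eps$ is a dilated copy of $G(\cH_\la)$ with $\la=\la_c(1+\eps)^d$. For large $d$, the first estimate in (\ref{H}) is due to Dickson and Liu \cite{DL}, and the second is proved in \cite{HLM} (see also \cite{CD}). We also use the lower bound $\Pr[|\cC_\0|=\infty]\ge c(\la-\la_c)$ for $\la$ close to $\la_c$ \cite{CD}.

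In the lattice model, cut $\R^d\setminus\Z^d$ periodically into bounded cells of equal volume $v_0$, one for each edge. Relate two points of cells if their edges have a common endpoint. Relate each lattice point to the cells of its incident edges. The edges whose cells meet $\cH_\la$ form a copy of $G_\eps$, where $1-e^{-\la v_0}=p_c+\eps$; here $\la_c$ denotes the value corresponding to $\eps=0$. The $G_\eps$-component of $x\in\Z^d$ has at most $|\cC_x|$ vertices, and is finite exactly when $\cC_x$ is. A lattice path from $x$ lifts to a path with as many steps, or one more if its last vertex is included. Also $\tau_\la(x,y)$ is within a factor 4 of the largest connection probability between the lattice points associated with $x$ and $y$. So (\ref{H}) follows from (\ref{T}), which implies the triangle condition and hence the mean-field behaviour of the susceptibility \cite{AN}.

Until the end of Section \ref{secfin} we work in this common setting, with $\la=\la_c+\eps$ and $0\le\eps\le1$. In both models the small parameter of $G_\eps$ is comparable to $\la-\la_c$, so the results will apply to $G_\eps$.

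We use the Mecke formula \cite{LP} and the sequential construction of components described in \cite{P22}. We also use the {\em BK inequality} \cite{vdB,HLM}: the probability that several increasing events are witnessed by disjoint finite sets of Poisson points is at most the product of their probabilities.

An {\em exploration} is a rule producing Borel sets $\varnothing=W_0\subset W_1\subset\cdots$, each lying in a deterministic bounded set, with $\vol(W_{i+1}\setminus W_i)\le C$. The set $W_{i+1}$ must be determined by the points found in $W_i$ and by auxiliary variables independent of $\cH_\la$. Given the first $i$ steps, the points outside $W_i$ form a Poisson process. Hence $M_i:=|\cH_\la\cap W_i|-\la\vol(W_i)$ has conditionally centred Poisson increments with bounded variance. By Chernoff's bound,
\begin{equation}\label{mart}
\Pr[|M_m|\ge s]\le2\exp(-cs^2/m),\qquad 0\le s\le m.
\end{equation}
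For $\la_c/2\le\mu\le\la$, the first $m$ steps at intensity $\la$ have density $\Lambda:=(\la/\mu)^{|\cH\cap W_m|}e^{-(\la-\mu)\vol(W_m)}$ relative to those at intensity $\mu$. Conditioning step by step gives
\begin{equation}\label{LR}
\E_\mu[-\log\Lambda]\le C(\la-\mu)^2\,\E_\mu\vol(W_m),\qquad \E_\mu[\Lambda^2]\le e^{C(\la-\mu)^2m}.
\end{equation}
In the {\em breadth-first exploration} from $x$, we list $\cC_x$ in order of graph distance from $x$, and $W_i$ is $A^+$ for $A$ the set of the first $i$ vertices (or all of them, if there are fewer).

The next lemma is proved by the entropy method of \cite{DM,Hu2}.

\begin{Lemma}\label{lemtail}
For all $k\ge1$ we have $\Pr[|\cC_x|\ge k]\le C(k^{-1/2}+\eps)$, and hence $\E[\min(|\cC_x|,k)]\le C(k^{1/2}+\eps k)$.
\end{Lemma}
\begin{proof}
By monotonicity in $k$, we may assume that $\eps\le k^{-1/2}$ and that $k$ is large. Put $\mu=\la_c-k^{-1/2}$, so that $\E_\mu|\cC_x|\le Ck^{1/2}$. The event $A:=\{|\cC_x|\ge k\}$ is determined by $k$ steps of the breadth-first exploration, and $\Pr_\mu[A]\le Ck^{-1/2}$. Squared Hellinger distance is at most relative entropy, so by (\ref{LR}),
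$$
\big(\Pr_\la[A]^{1/2}-\Pr_\mu[A]^{1/2}\big)^2\le Ck^{-1}\E_\mu|\cC_x|\le Ck^{-1/2}.\qedhere
$$
\end{proof}

\subsection{Paths and trees}

Fix $\kappa\ge1$. Given $t\ge1$, let $\sigma(x,y)$ be the probability that $G(\cH_\la^{x,y})$ has a path from $x$ to $y$ with at most $\kappa t$ steps. Let $\sigma^*(x,y)$ be the probability that it has one with between $t/\kappa$ and $\kappa t$ steps.

\begin{Lemma}\label{lempath}
If $t$ is large and $\eps\le\kappa/t$, then $\sigma\le C\tau_{\la_c-1/t}$. In particular $\sigma(x,y)\le Cg(x-y)$ and $\int\sigma(x,y)dy\le Ct$. Also
\begin{equation}\label{heat}
\sigma^*(x,y)\le Ct^{1-d/2},\qquad \int\sigma^*(x,y)g(y-z)\,dy\le Ct^{2-d/2}.
\end{equation}
\end{Lemma}
\begin{proof}
Thin $\cH_\la$ to intensity $\mu=\la_c-1/t$. A given path with at most $\kappa t$ steps survives with probability at least $(\mu/\la)^{\kappa t}\ge c$. With (\ref{H}), this gives the assertions about $\sigma$.

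On a path with at least $t/\kappa$ steps there are at least $ct^{d-1}$ ways to choose $d-1$ interior vertices. By the Mecke formula and the BK inequality,
$$
\sigma^*(x,y)\le Ct^{1-d}\int\sigma(x,y_1)\sigma(y_1,y_2)\cdots\sigma(y_{d-1},y)\,dy_1\cdots dy_{d-1}.
$$
Consider the part of the integral where a given one of the $d$ displacements exceeds $\sqrt t$. That factor is at most $Ct^{1-d/2}$, and the others integrate to at most $Ct^{d-1}$. By Young's inequality, the part where no displacement exceeds $\sqrt t$ is at most $C\|g\1_{D_{\sqrt t}}\|_{d/(d-1)}^d\le Ct^{d/2}$. This gives the first bound in (\ref{heat}). For the second, use the first where $\|y-z\|\le\sqrt t$, and use $g(y-z)\le t^{1-d/2}$ elsewhere.
\end{proof}

We use the tree-graph method of \cite{AN} in the following form. Suppose a set $F$ of $l$ Poisson points is joined to a fixed root $x$ by a tree whose leaves lie in $F$. Call $x$, the points of $F$, and the vertices with at least two children the {\em nodes}. Call the paths between consecutive nodes the {\em lines}. There are fewer than $2l$ lines, and they form one of finitely many {\em shapes}. Let $f\ge0$. By the Mecke formula and the BK inequality, the expected sum of $\prod_{y\in F}f(y)$ over such sets $F$ is at most $C$ times a sum over shapes. The term for a shape is the integral, over the positions of the nodes other than $x$, of $\prod_{y\in F}f(y)$ times the product of the probabilities of the lines. The same holds for forests with several fixed roots.

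\begin{Lemma}\label{lemball}
Fix $\delta>0$. The event that more than $\eps^{-2-\delta}$ vertices of $\cC_x$ lie within graph distance $\kappa/\eps$ of $x$ is negligible.
\end{Lemma}
\begin{proof}
Take $f=1$ and $t=1/\eps$. Each line integrates to at most $Ct$. So for each fixed $k$, the number of such vertices has $k$th moment $O(t^{2k})$.
\end{proof}

For bounded Borel $W\subset\R^d$, put
$$
a(W):=1+\sup_{z\in\R^d}\int_Wg(y-z)\,dy.
$$
Always $a(W)\le C(1+\vol(W)^{2/d})$. For explored sets we can do much better.

\begin{Lemma}\label{lemthin}
Fix $\delta>0$ and let $m\le\eps^{-9/4}$. For the breadth-first exploration from $x$, the event $\{a(W_m)>\eps^{-\delta}\}$ is negligible.
\end{Lemma}
\begin{proof}
Let $\Gamma$ consist of the first $m$ vertices, and put $U(z):=\sum_{y\in\Gamma}g(y-z)$. Then $a(W_m)\le C+C\max U(z)$, where the maximum is over the $O(m^d)$ points $z\in\Z^d$ within distance $2Rm$ of $x$. So it suffices to show for each $z$ that $\{U(z)>\eps^{-\delta/2}\}$ is negligible. Take $z=\0$ to simplify notation. Put $t:=\lceil1/\eps\rceil$ and $\beta:=t^{2-d/2}$. Since $d\ge7$, we have $\beta m/t\le1$.

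Consider a shape with $f=g$, in which all lines have at most $2t$ steps. Integrate from the leaves towards the root. We claim that each line passes to its parent node a function bounded by $Ch$. Indeed its lower node either lies in $F$ or has two children. By induction, the function there is at most $Cg$ or $Ch^2\le Cg$, and $g*g\le Ch$. So the shape contributes at most $C$.

Suppose also that one specified line has at least $t/(2l)$ steps. By (\ref{heat}), this line passes on at most $C\beta$. If its parent is not the root, the function at the parent is at most $C\beta h$, because the parent lies in $F$ or has another child. As $g*h\le C$, the next line again passes on at most $C\beta$, and so on. Thus the shape contributes at most $C\beta$.

Let $S_j$ be the set of vertices at graph distance $j$ from $x$, and let $\cG_j$ be the $\sigma$-algebra generated by $S_0,\ldots,S_j$. Given $\cG_j$, the other points form a Poisson process on a subset of $\R^d$. Put
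$$
Y_*:=\sum_{s<2t}\ \sum_{y\in S_s}g(y),\qquad Y_j:=\sum_{t\le s<2t}\ \sum_{y\in S_{j+s}}g(y).
$$
Fix $k$. By the first calculation, $\E Y_*^k\le C$. Any $l\le k$ of the vertices counted in $Y_j$ are joined to $S_j$ by a forest of geodesics. Each tree of this forest has a line with at least $t/(2l)$ steps. So by the second calculation, and since $g\le1$,
$$
\E[Y_j^k\mid\cG_j]\le C\sum_{l=1}^k(\beta|S_j|)^l\le C\beta|S_j|\quad\text{on the event }\{|S_j|\le m/t\}.
$$
For $0\le i<2t$ define
$$
Z_i:=\sum_{l\ge0}Y_{i+2lt}\,\1\Big\{\sum_{l'\le l}|S_{i+2l't}|\le m/t\Big\}.
$$
Note that $Y_j$ is $\cG_{j+2t}$-measurable. The conditional means of the summands of $Z_i$ add up to at most $C\beta m/t\le C$, and so do their conditional $k$th moments. Rosenthal's inequality for nonnegative adapted sequences \cite{Bu} bounds $\E Z_i^k$ by $C$ times the $k$th moment of the first total plus $C$ times the mean of the second. Hence $\E Z_i^k\le C$.

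Let $H$ be the graph distance from $x$ to the last vertex of $\Gamma$. Then $\sum_{j<H}|S_j|\le m$. So for some $i<t$, the terms with $j\equiv i\pmod t$ add up to at most $m/t$. For this $i$ we have $U(\0)\le Y_*+Z_i+Z_{i+t}$. Apply Markov's inequality with $k$ arbitrarily large, and a union bound over $i$.
\end{proof}

\subsection{Contact with the infinite component}

We now show that a large set with small $a(W)$ is unlikely to avoid the infinite component.

\begin{Proposition}\label{proprep}
Fix $\alpha>0$, and let $m\ge1/\alpha$ and $a\ge1$. For any exploration, the probability that $\vol(W_m)\ge\alpha m$, that $a(W_m)\le a$, and that no point of $\cH_\la\cap W_m$ lies in an infinite component of $G(\cH_\la)$, is at most
$$
4\exp(-c\eps^2m/a^2)+\exp(-c\eps m^{3/5}/a).
$$
\end{Proposition}

Given $n$, let $\cZ(\cX)$ be the set of points of $\cX$ which lie outside $D_n$ or are connected in $G(\cX)$ to such a point. Suppose $\cX$ is a Poisson process. By the sequential construction, given $\cZ=\cZ(\cX)$ the remaining points form a Poisson process, with the original intensity restricted to $D_n\setminus\cZ^+$.

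The next lemma combines the differential inequality of Duminil-Copin and Tassion \cite{DT} with a second moment estimate of capacity type (compare \cite{ASS}).

\begin{Lemma}\label{lemcontact}
Let $W\subset D_n$ be a Borel set with $v:=\vol(W)\ge1$, and put $a:=a(W)$ and $V:=\vol(W\cap\cZ(\cH_\la\setminus W)^+)$. Then, with $c$ independent of $W$ and $n$,
$$
\Pr[V\le c\eps v/a]\le\exp(-c\eps v^{3/5}/a).
$$
\end{Lemma}
\begin{proof}
Put $u:=v^{-2/5}$ and $\rho:=\1_{W^c}+u\1_W$. Let $\cP_s$ be a Poisson process of intensity $s\rho$. Let $F(s)$ be the probability of the event $A:=\{\cZ(\cP_s)\cap W=\varnothing\}$. This event says that no point of $\cP_s\cap W$ is adjacent to $\cZ(\cP_s\setminus W)$, so $F(\la)=\E e^{-\la uV}$. For Borel $D\subset D_n$ put
$$
\psi_s(D):=\int_{D^c}\rho(y)\,\Pr[y\leftrightarrow W\text{ in }G((\cP_s\cap D)^y)]\,dy,
$$
where the connection is automatic if $y\in W$.

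Condition on $\cZ(\cP_s)$, which determines $A$, and take $D=D_n\setminus\cZ(\cP_s)^+$. Inserting a point $y\notin D$ destroys $A$ whenever the connection in the definition of $\psi_s(D)$ occurs. Since $A$ depends on a bounded region, the Margulis--Russo formula \cite[Theorem 19.1]{LP} gives
\begin{equation}\label{russo}
-F'(s)\ge F(s)\inf_D\psi_s(D).
\end{equation}
We shall show that $\psi_\mu(D)\ge cuv/a$ for all $D$, if $\mu<\la_c$ is close enough to $\la_c$. As $\psi_s$ is nondecreasing in $s$, integrating (\ref{russo}) over $[\la_c,\la]$ then gives $\E e^{-\la uV}\le\exp(-c\eps uv/a)$. The lemma follows from this by Markov's inequality.

Put $\chi:=(\la_c-\mu)^{-1}$. Below, $z$ ranges over the complement of $D_{n+R}$. Let $\mathcal K_z$ be the component of $z$ in $G((\cH_\mu\setminus W)^z)$, and put
$$
V_z:=\vol(W\cap\mathcal K_z^+),\qquad J:=\int\E[\min(uV_z,1)]\,dz.
$$
The probability that $z\leftrightarrow W$ in $G(\cP_\mu^z)$ equals $1-\E e^{-\mu uV_z}$, which is at least $c\E[\min(uV_z,1)]$. On a path from $W$ to $z$, the first vertex $y$ outside $D$ is a Poisson point. Splitting the path at $y$, and using the Mecke formula, the BK inequality and (\ref{H}), we obtain
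\begin{equation}\label{SL}
J\le C\chi\psi_\mu(D).
\end{equation}

Let $X_z$ be the number of points of $\cH_\mu\cap W$ connected to $z$ in $G(\cH_\mu^z)$. By (\ref{H}), $\int\E X_z\,dz\ge cv\chi$ once $\mu$ is close enough to $\la_c$. Splitting at distance $v^{1/5}$ gives
$$
\sup_{x}\int_Wh(y-x)\,dy\le Cav^{2/5}+v\cdot v^{-3/5}\le Ca/u.
$$
By the tree-graph bound for two points $x,y\in W$, the probability that both are joined to $z$ has integral over $z$ at most $C\chi h(x-y)$. Hence $\int\E X_z^2\,dz\le Cv\chi a/u$.

On a path from $z$ to a point counted by $X_z$, the vertex following the last visit to $\mathcal K_z$ lies in $W\cap\mathcal K_z^+$. Given $\mathcal K_z$, the other points form a Poisson process on a subset of $\R^d$. So by the Mecke formula and (\ref{H}), $\E[X_z\mid\mathcal K_z]\le CaV_z$. Now split $\E X_z$ according to whether $uV_z\le1$, and apply the Cauchy--Schwarz inequality to the part where $uV_z>1$. This gives
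$$
cv\chi\le C(a/u)J+C(v\chi aJ/u)^{1/2}.
$$
Thus $J\ge cuv\chi/a$, and (\ref{SL}) yields the required bound on $\psi_\mu(D)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proprep}]
We compare two martingales, an idea which goes back to \cite{AKN} and is applied to finite supercritical clusters in \cite{Hu1}. By Fatou's lemma we may take $n$ large and replace the last condition of the event by $W_m\cap\cZ=\varnothing$, where $\cZ:=\cZ(\cH_\la)$. Call the resulting event $A$.

Run the same exploration rule on $\cH':=\cH_\la\setminus\cZ$, obtaining sets $W_i'$. Conditionally on $\cZ$, the bound (\ref{mart}) applies to
$$
M_m':=|\cH'\cap W'_m|-\la\vol(W'_m\setminus\cZ^+).
$$
On $A$ the two explorations coincide, and $\cZ=\cZ(\cH_\la\setminus W_m)$. Therefore $M_m'-M_m=\la V$ on $A$, where $V$ is as in Lemma \ref{lemcontact} with $W=W_m$. Apply that lemma conditionally on the first exploration. It shows that $\Pr[A\cap\{V\le c\eps m/a\}]\le\exp(-c\eps m^{3/5}/a)$. On the rest of $A$, one of $|M_m|$ and $|M_m'|$ is at least $c\eps m/a$, and we use (\ref{mart}).
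\end{proof}

\subsection{Finite components}\label{secfin}

\begin{Proposition}\label{propfin}
Fix $\delta>0$. The following event is negligible: $\cC_x$ is finite, and it either has more than $\eps^{-2-\delta}$ vertices or contains a path from $x$ with more than $\eps^{-1-\delta}$ steps.
\end{Proposition}
\begin{proof}
We may assume $\delta\le1/4$. Put $m:=\lceil\eps^{-2-\delta/2}\rceil$ and explore breadth-first from $x$. If $m\le|\cC_x|<\infty$, then $W_m$ contains at least $m-1$ Poisson points, all in finite components. By (\ref{mart}) and Lemma \ref{lemthin}, apart from a negligible event we then have $\vol(W_m)\ge m/(2\la)$ and $a(W_m)\le\eps^{-\delta/8}$. So Proposition \ref{proprep} shows that $\{m\le|\cC_x|<\infty\}$ is negligible.

Let $\ell:=\lceil\eps^{-1-\delta}\rceil$. Let $A$ be the event that $|\cC_x|<m$ and some path from $x$ has $\ell$ steps. Put $\mu:=\la_c-\eps$. Choosing $j$ vertices on such a path, and using the Mecke formula, the BK inequality and (\ref{H}), we get $\binom{\ell}{j}\Pr_\mu[A]\le(C_1/\eps)^j$ for a constant $C_1$. Taking $j=\lfloor\eps\ell/(eC_1)\rfloor$ gives $\Pr_\mu[A]\le e^{-j}$. Since $A$ is determined by $m$ steps of the exploration, (\ref{LR}) and the Cauchy--Schwarz inequality give
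$$
\Pr_\la[A]\le C\exp(C\eps^{-\delta/2}-c\eps^{-\delta}).\qedhere
$$
\end{proof}

\subsection{Regularity of the invasion}

We return to the two weighted graphs. Almost surely all weights are distinct. The following fact is known \cite{LPS}; we include its short proof.

\begin{Lemma}\label{lemsame}
If $x$ and $y$ lie in the same tree, then $I(x)\cap I(y)\ne\varnothing$.
\end{Lemma}
\begin{proof}
It suffices to show that $I(x)\triangle I(y)$ is finite when $e=xy$ is an edge of the forest. Let $Q$ and $Q'$ be the components of $x$ and $y$ in the graph of edges lighter than $e$. Now $e$ is the lightest edge leaving some finite set, which contains $x$, say. So $Q$ is finite and omits $y$. The invasion from $x$ fills $Q$ and then crosses $e$. If $Q'$ is infinite, it then copies the invasion from $y$. Otherwise both invasions pass through the state $Q\cup Q'$, and they agree from then on.
\end{proof}

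For an invasion from $x$, the {\em depth} of a vertex is its distance from $x$ in the invasion tree, and the {\em head} of $e_i$ is $x_i$. Let $v_\eps$ be the first invaded vertex which lies in an infinite component of $G_\eps$. Let $I_\eps=I_\eps(x)$ be the set of vertices invaded before it, or all of $I(x)$ if there is no such vertex. The following facts are immediate from the definition of the invasion.
\begin{itemize}
\item Before $v_\eps$, the invasion visits finite components of $G_\eps$ one at a time. It fills each of them before crossing another edge of weight greater than $\eps$.
\item If an invaded edge is heavier than all later ones, then all later vertices descend from its head.
\item After $v_\eps$, only edges of $G_\eps$ are invaded, and all vertices descend from $v_\eps$.
\end{itemize}
By Lemma \ref{lemtail}, $G_0$ has no infinite component. Hence $I(x)$ is a union of components of $G_0$.

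Fix $\delta\in(0,1/(4d+24)]$. For $K\ge1$, call $x$ {\em $K$-regular} if its invasion uses no weight greater than 1, and for all $\eps\in(0,1]$:
\begin{enumerate}
\item[(R1)] $|I_\eps|\le K\eps^{-2-\delta}$;
\item[(R2)] all vertices of $I_\eps\cup\{v_\eps\}$ have depth at most $K\eps^{-1-\delta}$;
\item[(R3)] at most $K\eps^{-2-\delta}$ vertices of $I(x)$ have depth at most $1/\eps$.
\end{enumerate}
If $w(e_i)>\eps$, then $x_0,\ldots,x_{i-1}\in I_\eps$ and $x_i\in I_\eps\cup\{v_\eps\}$. So if $x$ is $K$-regular and $x_i$ has depth $n$, then
\begin{equation}\label{weights}
w(e_i)\le Ki^{-1/2+\delta},\qquad w(e_i)\le\eta(n):=\min(1,Kn^{-1+\delta}).
\end{equation}

\begin{Proposition}\label{propreg}
(i) In the Euclidean model, the $K$-regular vertices have positive intensity for some $K$.

(ii) In the lattice model, $\Pr[\0\text{ is not $K$-regular}]=O(K^{-A})$ for every $A$.
\end{Proposition}
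\begin{proof}
Put $\gamma:=\delta/4$. For small $\eps$, set
$$
\eps':=\eps+\eps^{1+2\gamma},\qquad m:=\eps^{-2-\gamma},\qquad\ell:=\eps^{-1-\gamma},\qquad k:=\lceil\eps^{-\gamma}\rceil.
$$
Call an edge a {\em link} if its weight lies in $(\eps,\eps']$. Let $A_\eps$ be the event that the following hold for every vertex $u\in D_{\eps^{-7}}$.
\begin{enumerate}
\item[(a)] If the $G_\eps$-component of $u$ is finite, it has at most $m$ vertices and no path from $u$ with more than $\ell$ steps.
\item[(b)] If $e=uu'$ is a link, and the component of $u$ in the graph of edges lighter than $e$ is finite and omits $u'$, then it has at most $m$ vertices.
\item[(c)] There is no sequence of $k$ distinct $G_\eps$-components, each with at most $m$ vertices, such that the first contains $u$ and consecutive ones are joined by links.
\item[(d)] At most $m$ vertices lie within $G_\eps$-distance $1/\eps$ of $u$.
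\end{enumerate}

We check that $A_\eps^c$ is negligible by bounding the expected number of offending vertices. For (a) and (d), use Proposition \ref{propfin} and Lemma \ref{lemball}. For (b), integrate over the weight $s\in(\eps,\eps']$ of $e$. Deleting $e$ in the lattice model, or $u'$ in the Euclidean model, does not change the component in question. So Proposition \ref{propfin} for $G_s$ applies.

For (c), grow the components in turn, summing over the link to the next one. Given the components grown so far, the expected number of links from the latest one to unexplored vertices is at most $C\eps^{1+2\gamma}$ times its size. Given such a link, the next component is grown in the unexplored part of the graph. Its size is therefore stochastically dominated by that of an unconditioned component. By Lemma \ref{lemtail}, the expected number of sequences starting from $u$ is at most
$$
\big(C\eps^{1+2\gamma}\eps^{-1-\gamma}\big)^{k-1}=(C\eps^\gamma)^{k-1}.
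$$

Take $\eps_0$ small, and define $\eps_j\downarrow0$ by $\eps_j'=\eps_{j-1}$. An interval $[s,2s]$ contains at most $Cs^{-2\gamma}$ of the $\eps_j$. Hence the complement of $A_*:=\bigcap_{j\ge0}A_{\eps_j}$ is negligible in $\eps_0$. We claim that on $A_*$, a vertex $x\in[-1,1]^d$ is $\eps_0^{-6}$-regular provided that
\begin{equation}\label{start}
|I_{\eps_0}(x)|\le\eps_0^{-5}\ \text{ and its invasion uses no weight greater than }1.
\end{equation}

To prove the claim, we show by induction on $j\ge1$ that with $\eps=\eps_j$, passing from $v_{\eps'}$ to $v_\eps$ adds at most $km$ vertices and increases the maximal depth by at most $k(\ell+1)$. Summing these bounds, we find that $|I_{\eps_j}|$ and the maximal depth in $I_{\eps_j}\cup\{v_{\eps_j}\}$ are at most
\begin{equation}\label{sums}
\eps_0^{-5}+C\eps_j^{-2-\delta}\qquad\text{and}\qquad\eps_0^{-5}+C\eps_j^{-1-\delta}
\end{equation}
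respectively. Invaded edges have bounded length. So the second bound ensures that all vertices to which we apply (a)--(d) lie in $D_{\eps^{-7}}$.

Let $v:=v_{\eps'}$, and suppose $v\ne v_\eps$. After $v$, the invasion uses only edges of $G_{\eps'}$ and stays among the descendants of $v$. Follow the tree path from $v$ to any vertex invaded no later than $v_\eps$. Until it reaches $v_\eps$, this path runs through distinct finite components of $G_\eps$, joined by links. By (a) and (c), applied successively along the path, it takes at most $\ell$ steps in each component and meets fewer than $k$ of them. This proves the depth bound. By local finiteness, it also shows that $v_\eps$ exists.

Let $f_1$ be the heaviest edge invaded after $v$, let $f_2$ be the heaviest invaded after $f_1$, and so on, ending with the edge whose head is $v_\eps$. These edges are links, and they all lie on the tree path from $v$ to $v_\eps$. So there are fewer than $k$ of them. The vertices invaded between $f_{i-1}$ and $f_i$ (starting with $v$, if $i=1$) form a finite component of the graph of edges lighter than $f_i$. By (b), there are at most $m$ of them. This completes the induction.

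Now (R1) and (R2) follow from (\ref{sums}), by monotonicity in $\eps$ and the inequality $\eps_{j-1}\le2\eps_j$. A vertex of depth at most $1/\eps_j$ either lies in $I_{\eps_j}$ or is within $G_{\eps_j}$-distance $1/\eps_j$ of $v_{\eps_j}$. So (R3) follows from (\ref{sums}) and (d). The claim is proved.

In the Euclidean model, every vertex in an infinite component of $G_{\eps_0}$ satisfies (\ref{start}). The expected number of such vertices in $[-1,1]^d$ is at least $c\eps_0$. By the Cauchy--Schwarz inequality, the contribution of $A_*^c$ to this expectation is $o(\eps_0)$. This gives (i).

In the lattice model all weights are less than 1. Realize $G_{\eps_0}$ by a Poisson process as before, and generate the exact weights from the occupied cells using auxiliary variables. Let $W_i$ be the union of the cells of the edges incident to the first $i$ vertices invaded from $\0$. This is an exploration, with $\vol(W_n)\ge cn$ and $a(W_n)\le Cn^{2/7}$. If $|I_{\eps_0}|\ge n$, then no point of $W_n$ lies in an infinite component. By Proposition \ref{proprep} with $n=\lfloor\eps_0^{-5}\rfloor$, this has probability at most $5\exp(-c\eps_0^{-1/7})$. So (\ref{start}) fails only on a negligible event, and (ii) follows.
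\end{proof}

\subsection{Meeting probability}

Let $x\ne y$ be vertices; in the Euclidean model we add them to the Poisson process. If $I(x)\cap I(y)\ne\varnothing$, define the {\em meeting depth} $n(x,y)$ as follows. If $y\in I(x)$, it is the depth of $y$ in the invasion from $x$. Otherwise let $zz'$ be the first edge by which the invasion from $y$ enters $I(x)$, with $z'\in I(x)$. Then $n(x,y)$ is the larger of the depth of $z$ in the invasion from $y$ and the depth of $z'$ in the invasion from $x$.

\begin{Proposition}\label{propmeet}
If $N^\delta\ge K$, then the probability that $x$ and $y$ are $K$-regular, $I(x)\cap I(y)\ne\varnothing$ and $n(x,y)\ge N$ is at most $CN^{3-d/2+(d+6)\delta}$.
\end{Proposition}
\begin{proof}
The exponent is at most $-1/4$. So by dyadic summation it is enough to treat the event that $n(x,y)\in[N,2N)$, for large $N$. Put $t:=\lfloor N^{1-2\delta}\rfloor$. By (\ref{weights}), invaded edges whose heads have depth at least $N/2$ belong to $G_{2/t}$.

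Write $(x_i)$ and $(y_j)$ for the two invasions. Call $x_i$ {\em admissible} if its depth is less than $2N$, and for every $n\ge1$ at most $Kn^{2+\delta}$ of $x_0,\ldots,x_i$ have depth at most $n$. Define admissibility of $y_j$ likewise, and put $\eta_j:=\eta(1+\text{depth of }y_j)$. By (R3), for a regular root every vertex of depth less than $2N$ is admissible. Whether or not the roots are regular,
\begin{equation}\label{counts}
|\{i:x_i\text{ is admissible}\}|\le CN^{2+2\delta},\qquad\sum_{j:\,y_j\text{ admissible}}\eta_j\le CK^2N^{1+2\delta}\le CN^{1+4\delta}.
\end{equation}

Suppose first that $y\notin I(x)$, and let $zz'$ be as above. Since $I(x)$ is a union of components of $G_0$, we have $w(zz')>0$. By (\ref{weights}), $w(zz')\le\eta(1+n')$, where $n'$ is the smaller of the two depths. Also the invasion from $y$ up to $z$ is disjoint from the invasion from $x$ up to $z'$. Hence the following event $A$ occurs, or else its version with $x$ and $y$ interchanged: there exist $i'$ and $j$ such that
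\begin{itemize}
\item $\{x_0,\ldots,x_{i'}\}$ and $\{y_0,\ldots,y_j\}$ are disjoint, and $0<w(x_{i'}y_j)\le\eta_j$;
\item $x_{i'}$ has depth in $[N,2N)$, $y_j$ has depth less than $2N$, and both roots are $K$-regular.
\end{itemize}

Given $i$ and $j$, call a vertex {\em new} if it is not among $x_0,\ldots,x_i$, $y_0,\ldots,y_j$. Let $H_{ij}$ be the event that these two lists are disjoint and that $x_i$ and $y_j$ are admissible. Let $A_{ij}$ be the event that $G_{2/t}$ has a path with between $t$ and $2t$ steps, from $x_i$ through new vertices to a new vertex $u$ with $0<w(uy_j)\le\eta_j$. If $A$ occurs, then $H_{ij}\cap A_{ij}$ occurs for each of the $t$ ancestors $x_i$ lying between $t$ and $2t-1$ steps above $x_{i'}$. Therefore
\begin{equation}\label{pairs}
t\,\Pr[A]\le\sum_{i,j}\Pr[H_{ij}\cap A_{ij}].
\end{equation}

Condition on the two partial invasions, and suppose $H_{ij}$ holds. In the Euclidean model, the conditioning specifies the listed points and says that a certain union of balls contains no others. So the new points form a Poisson process on the complement of that union. The point $u$ must lie in a shell of volume at most $C\eta_j$. In the lattice model, the conditioning involves only edges incident to $x_0,\ldots,x_{i-1}$ or $y_0,\ldots,y_{j-1}$. So the weights of the path and of $uy_j$ are still independent with their original law, and there are boundedly many choices of $u$. In both cases (\ref{heat}) bounds the conditional probability of $A_{ij}$ by $C\eta_jt^{1-d/2}$. By (\ref{counts}) and (\ref{pairs}),
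$$
\Pr[A]\le CN^{3+6\delta}t^{-d/2}\le CN^{3-d/2+(d+6)\delta}.
$$

Now suppose $y\in I(x)$. Then $t$ admissible ancestors $x_i$ of $y$ are joined to $y$ by paths in $G_{2/t}$ which have between $t$ and $2t$ steps and avoid $x_0,\ldots,x_{i-1}$. Conditioning on $x_0,\ldots,x_i$ in the same way gives the smaller bound $CN^{2+2\delta}t^{-d/2}$.
\end{proof}

\subsection{Proof that there are infinitely many trees}

\begin{proof}[Proof of Theorem \ref{thE} and of the first assertion of Theorem \ref{thL}]
Using Proposition \ref{propreg}, fix $K$ such that the $K$-regular vertices have intensity $\rho>0$. Suppose $x$ and $y$ are distant $K$-regular vertices in the same tree. By Lemma \ref{lemsame} their invasions meet. Since the invaded edges have bounded length, $n(x,y)\ge c\|x-y\|$. By Proposition \ref{propmeet}, this event has probability at most $C\|x-y\|^{-1/4}$.

Let $N_s$ be the number of $K$-regular vertices in $[0,s)^d$. Let $N_s'$ be the number of ordered pairs of such vertices, equal or not, that lie in the same tree. Summing over pairs (by the Mecke formula, in the Euclidean model) gives $\E N_s'=o(s^{2d})$. By the ergodic theorem, $s^{-d}N_s\to\rho$ in probability. If the forest has at most $k$ trees, then $N_s'\ge N_s^2/k$ for all $s$, by the Cauchy--Schwarz inequality. Hence for each $k$ this has probability zero.
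\end{proof}

\subsection{Proof that the trees have dimension six}

We now consider only the lattice model. Under (\ref{T}), Hutchcroft, Michta and Slade \cite[Theorem 1.1]{HMS} proved that for $0<s<p_c$,
\begin{equation}\label{mass}
\Pr[x\leftrightarrow y\text{ in }G_{-s}]\le C\exp(-cs^{1/2}\|x-y\|).
\end{equation}

\begin{Lemma}\label{lemdisp}
Fix a small $\delta>0$. The event that some vertex of $I(\0)$ with depth at most $N$ lies outside $D_{N^{1/2+\delta}}$ is negligible in $1/N$.
\end{Lemma}
\begin{proof}
Put $\gamma:=\delta/4$. By Proposition \ref{propreg}, with $\gamma$ in place of $\delta$, we may assume that $\0$ is $N^\gamma$-regular. Let $\sqrt N\le n\le N$ and $t:=\lceil nN^{-2\gamma}\rceil$. By (\ref{weights}), the part of a tree path between depths $n$ and $2n$ lies in $G_{2/t}$. Cut it into at most $N^{2\gamma}+1$ pieces of at most $t$ steps.

We have $\sqrt{N/t}\ge cN^\gamma$. So by Lemma \ref{lempath} and (\ref{mass}), the following event is negligible: some path in $G_{2/t}$ with at most $t$ steps, starting in $D_{LN}$, has endpoints more than $\sqrt N$ apart. Sum over dyadic values of $n$. Outside a negligible event, the total displacement is at most $C\sqrt N+CN^{1/2+2\gamma}\log N$.
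\end{proof}

\begin{proof}[Proof of (\ref{twopt}) and (\ref{dim})]
Let $r:=\|x-y\|$ be large, and put $N:=r^{2-8\delta}$ and $K:=N^\delta$. Then $N^{1/2+\delta}=o(r)$. By Proposition \ref{propreg} and Lemma \ref{lemdisp}, outside an event negligible in $1/r$ both vertices are $K$-regular, and $n(x,y)\ge N$ if their invasions meet. So Lemma \ref{lemsame} and Proposition \ref{propmeet} bound the left side of (\ref{twopt}) by $Cr^{6-d+O(\delta)}$. Since $\delta$ may be arbitrarily small, (\ref{twopt}) follows.

By translation invariance, it is enough to prove (\ref{dim}) for the tree $T$ containing $\0$. By (\ref{twopt}), $\E|T\cap D_s|\le Cs^{6+\delta}$. Markov's inequality and the Borel--Cantelli lemma along dyadic $s$ show that the upper limit in (\ref{dim}) is at most 6.

For the lower limit, let $\delta$ and then $\eps$ be small. Put
$$
K:=\eps^{-\delta},\quad N:=\lceil\eps^{-1+\delta}\rceil,\quad m:=\lceil\eps^{-2+10\delta}\rceil,\quad k:=\lceil\eps^{-2+20\delta}\rceil,\quad r:=\eps^{-1/2-3\delta}.
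$$
Call the successive components of $G_0$ invaded from $\0$ the {\em trials}. When a trial begins, the edges leaving the previously invaded set all have positive weight, and the edges not incident to that set are unexamined. So, given the past, the size of a trial is stochastically dominated by that of an unconditioned component of $G_0$. Each of the following statements fails with probability $O(\eps^\delta)$.
\begin{enumerate}
\item {\em The origin is $K$-regular and $I_\eps\subset D_r$.} This follows from Proposition \ref{propreg}, (R2) and Lemma \ref{lemdisp}.
\item {\em The first $N$ trials lie in $I_\eps$.} Indeed $v_\eps$ is the first vertex of a trial, and it is joined to infinity by edges of $G_\eps$ which are unexamined when that trial begins. By Lemma \ref{lemtail}, this has conditional probability at most $C\eps$ at each trial.
\item {\em The first $N$ trials have total size at least $m$.} Suppose $\0$ is $K$-regular. By (\ref{weights}), if an edge first examined at step $i$ later starts a trial, then its weight lies in $(0,Ki^{-1/2+\delta}]$. The expected number of edges with such a weight examined in the first $m$ steps is at most $CKm^{1/2+\delta}\le C\eps^\delta N$. Now use Markov's inequality.
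\item {\em One of the first $N$ trials has more than $k$ vertices.} By Lemma \ref{lemtail}, the sum of their sizes, each truncated at $k$, has mean at most $CNk^{1/2}\le C\eps^\delta m$. Now use Markov's inequality and statement 3.
\end{enumerate}

For $x\in\Z^d$, let $\Phi(x)$ be the first component of $G_0$ invaded from $x$ which has more than $k$ vertices and lies within distance $r$ of $x$, if there is one. We have shown that $\Phi(\0)$ exists with probability $1-O(\eps^\delta)$. In that case all vertices $x$ with $\Phi(x)=\Phi(\0)$ belong to $T\cap D_{2r}$.

Put $b:=\eps^\delta k^{3/2}$. Let each vertex $x$ which shares the value $\Phi(x)$ with at most $b$ vertices, itself included, spread unit mass uniformly over $\Phi(x)$. The origin receives mass at most $b/k$. It receives none unless its $G_0$-component has more than $k$ vertices. By translation invariance, the expected mass sent equals the expected mass received. So by Lemma \ref{lemtail}, the origin sends mass with probability at most $Cbk^{-3/2}=C\eps^\delta$. Therefore
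$$
\Pr\big[\,|T\cap D_{2r}|\le\eps^{-3+31\delta}\,\big]\le C\eps^\delta.
$$
By the Borel--Cantelli lemma along $\eps=2^{-j}$, the lower limit in (\ref{dim}) is almost surely at least $(3-31\delta)/(1/2+3\delta)$. Letting $\delta\downarrow0$ completes the proof.
\end{proof}

\end{document}
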